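\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Af}{{\mathbb A}_f}
\newcommand{\Fbar}{{\overline F}}
\newcommand{\Qbar}{{\overline \Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\trho}{{\tilde\rho}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\disc}{disc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title{Twists of a Shimura curve and finite descent on $z^6=f(x,y)$}
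\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 11D41, 11G18, 14G12, 14H30}
\keywords{finite descent, section conjecture, generalized Fermat equation, Shimura curve, potential modularity}

\begin{abstract}
We study descent along finite \'etale covers of the projective curves $z^6=f(x,y)$, for every $f$ that splits over $\Q$ and for almost every $f$ with real roots. At a suitable prime, every adelic point that survives descent is a rational point. No assumption on Mordell--Weil ranks is made. Hence finite descent is the only obstruction to the Hasse principle, and Stoll's conjecture holds whenever the equation has no nontrivial solution. Granting the recently announced $p$-adic section conjecture, the corresponding cases of Grothendieck's section conjecture follow. The proof combines potential modularity with a $p$-adic isogeny theorem on the Shimura curve of discriminant $6$.
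\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $C$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $F$. An adelic point $P=(P_w)$ of $C$ \emph{survives descent} if every torsor over $C$ under a finite $F$-group scheme has a twist to which all the $P_w$ lift. Rational points survive. Stoll \cite{Sto} conjectured that nothing else does, archimedean coordinates being taken up to connected components.

Call $C$ a \emph{sextic Kummer curve} if it is given with a morphism $t\colon C\to\PP^1$ that is geometrically Galois with abelian group, has at least three branch points, and has ramification index $6$ above each of them. Its ramification points are called \emph{trivial}. The main example is $z^6=f(x,y)$, with $f$ a squarefree binary form of degree divisible by $6$; the trivial points are those with $z=0$. Other examples are the smooth complete intersection curves of diagonal sextics in $\PP^n$, for $n\ge2$.

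\begin{theorem}\label{T:split}
Let $F$ be totally real, and let $v$ be a place with $F_v=\Q_3$. Let $C$ be a sextic Kummer curve whose branch points lie in $\PP^1(F)$. If $P$ survives descent, then $P_v\in C(F)$. If moreover $P_v$ is trivial, then $P$ is the adelic point attached to this rational point.
\end{theorem}

\begin{theorem}\label{T:generic}
Let $f\in\Z[x,y]$ be a form of degree $n$ divisible by $6$, with real roots and Galois group $S_n$. Let $p\equiv2\pmod3$ be an odd prime such that $p^2\nmid\disc f$, and such that $f(x,1)$ has one double root and $n-2$ simple roots in ${\mathbb F}_p$. Let $C$ be the curve $z^6=f(x,y)$ over $\Q$. If $P$ survives descent, then $P_p\in C(\Q)$.

For fixed $n$, these hypotheses hold for $100\%$ of the forms with real roots, ordered by the size of their coefficients, and hence for a positive proportion of all forms.
\end{theorem}

\begin{corollary}\label{C:main}
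Let $C/F$ be a curve as in either theorem.
\begin{enumerate}
\item[(a)] If $C(F)=\emptyset$, then some finite \'etale torsor over $C$ has no twist with points everywhere locally.
\item[(b)] If $C$ has no nontrivial rational point, then Stoll's conjecture holds for $C$, and for every curve with a nonconstant $F$-morphism to $C$.
\item[(c)] Grant the $p$-adic section conjecture, announced in \cite{OAI}. Then $\pi_1(C)\to\Gal(\Fbar/F)$ splits if and only if $C(F)\ne\emptyset$. For the curves in \textup{(b)}, every section comes from a rational point.
\end{enumerate}
\end{corollary}

Only part (c) depends on \cite{OAI}. The results stop short of Stoll's conjecture in one respect: when $P_v$ is a nontrivial rational point, we do not prove that $P$ agrees with it at the other places.

\subsection{Previous work on descent}

Darmon and Granville \cite{DG} used \'etale descent to prove finiteness theorems for $z^m=f(x,y)$ and for generalized Fermat equations. Poonen, Schaefer and Stoll \cite{PSS} solved $x^2+y^3=z^7$ by a nonabelian descent and a local test, followed by Chabauty's method and the Mordell--Weil sieve. Nothing guaranteed that these steps would succeed. Stoll's conjecture is the precise form of the expectation that descent and local conditions miss nothing.

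For projective curves the basic known case is \cite{Sto}: the conjecture holds if $C$ has a nonconstant map to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups. The Fermat curves themselves were treated recently in \cite{Ste,Fer}, by means of modular curves. When $F$ has no CM subfield, Betts and Stix \cite{BS} proved that the surviving points have finite image in $C(F_v)$ for each finite place $v$. Our theorems identify this finite set at one place. See \cite{BKL} for an approach by the Chabauty--Kim method.

The idea of applying modularity to a surviving adelic point is due to Helm and Voloch \cite{HV}, who treated integral points on twists of affine modular curves. It was taken up in \cite{Sti,PVZ,BG}. Alp\"oge \cite{Alp} used families of abelian varieties attached to cocompact triangle groups, with potential modularity, to bound the heights of rational points on certain complete curves. We draw on both ideas, and on Ribet's treatment of $\Q$-curves \cite{Rib}.

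An effective form of Vojta's conjecture has been announced; see the account in \cite{Mel}. It would make $C(F)$ computable. A surviving adelic point has no evident height, so such bounds do not answer the question studied here, and we do not use them.

\subsection{Why projective curves are difficult}

\subsubsection{The curve is not a moduli space}

A surviving point gives a Galois representation, and modularity may turn it into an abelian variety. On a modular curve this already produces a rational point. Our curves only admit ramified maps to a Shimura curve, and the point so produced has no apparent reason to lift to $C$. We must prove that it equals the image of $P_v$.

\subsubsection{Tate's isogeny theorem fails over $p$-adic fields}

A local Galois representation usually does not determine a local point. It does so when the associated Weil group representation is irreducible (Section~\ref{S:tate}). We call such places \emph{rigid}.

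\subsubsection{There are no cusps}

The abelian surfaces involved have potentially good reduction everywhere, and we have no control over $P$. Nevertheless every place with $F_v=\Q_3$ is rigid for at least two of the three maps to the Shimura curve given by any three branch points (Section~\ref{S:test}).

The method does not reach the signature $(2,3,7)$ of \cite{PSS}. The Shimura curve there belongs to a cubic field, and leads to Hilbert modular forms of partial weight one, for which no construction of abelian varieties is known.

\section{Notation}

Throughout, $F$ is a totally real number field and $G_F=\Gal(\Fbar/F)$. For each place $w$ we fix $\Fbar\subset\Fbar_w$, which gives a decomposition group $G_w\subset G_F$. The finite adeles of $\Q$ are denoted $\Af$.

Abelian varieties are taken up to isogeny, so groups of homomorphisms are $\Q$-vector spaces. We write $V(A)$ for the Tate module of $A$ with coefficients in $\Af$, and $V_\ell(A)$ for its $\ell$-component. If a number field $E$ acts on $A$ and $\lambda$ is a finite place of $E$, then $V_\lambda(A)$ is the $\lambda$-component. An automorphism $\sigma$ of an algebraically closed ground field gives a conjugate $\sigma A$ and a bijection $\sigma\colon V(A)\to V(\sigma A)$.

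\section{The theory behind the descent}\label{S:descent}

Let $P$ survive descent on $C$. By \cite[Theorem 2.1]{HS}, there is a section $s$ of $\pi_1(C)\to G_F$ whose restriction to each $G_w$ is conjugate, under the geometric fundamental group, to the section of $P_w$. The image of $s$ corresponds to a pro-\'etale cover $C_s\to C$ over $F$ such that
\begin{itemize}
\item $(C_s)_\Fbar$ is the universal pro-\'etale cover of $C_\Fbar$, and
\item each $P_w$ lifts to a point $\tilde P_w\in C_s(F_w)$.
\end{itemize}
Conversely these properties imply that $P$ survives. They persist over finite extensions of $F$. We fix $C_s$ and the $\tilde P_w$.

\begin{lemma}\label{L:root}
If the divisor of $u\in F(C)^\times$ is divisible by $6$, then there is $\phi\in F(C_s)$ with $\phi^6\in F^\times u$.
\end{lemma}

\begin{proof}
A sixth root $\phi_0$ of $u$ defines an \'etale cover, so it lies in $\Fbar(C_s)$. The cocycle $\sigma\phi_0/\phi_0$ has values in $\Fbar^\times$. By Hilbert's Theorem 90, a constant multiple of $\phi_0$ is $G_F$-invariant.
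\end{proof}

We also need the following result.

\begin{theorem}[{\cite[Theorem 8.2]{Sto}}]\label{T:stoll}
Let $Z$ be a finite subscheme of a smooth projective curve of positive genus over a number field. If $P$ survives descent and $P_w$ lies in $Z$ for a set of places of density $1$, then $P$ is a rational point of $Z$.
\end{theorem}

\section{The modular interpretation}

\subsection{The Shimura tower}

See \cite[Chapter III]{BC} and \cite[\S3.1]{Elk} for the facts in this subsection. Let $B$ be the quaternion algebra over $\Q$ of discriminant $6$, and let $\OO$ be a maximal order. Let $V_0$ be $B$ viewed as a left $B$-module. We identify $\End_B(V_0)$ with $B$, letting $b$ act as right multiplication by its conjugate $\bar b$.

Let $\Omega$ be an algebraically closed field of characteristic $0$. Let $\Sh(\Omega)$ be the set of isomorphism classes of pairs $(A,\eta)$, where $A$ is an abelian surface over $\Omega$ with an action of $B$, and $\eta\colon V_0\otimes\Af\to V(A)$ is a $B$-linear isomorphism. Automorphisms of $\Omega$ act on the left. The group $(B\otimes\Af)^\times/\Q^\times$ acts on the right by $(A,\eta)g=(A,\eta g)$. Put
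\[
N=\{g\in(B\otimes\Af)^\times : g_\ell\in\Q_\ell^\times\OO_\ell^\times\text{ for all }\ell\ge5\},\qquad \calK=N/\Q^\times .
\]
Thus $N$ is the normalizer of $\OO\otimes\hat\Z$, and $\calK$ is profinite. For $U\subseteq\calK$ open, $\Sh(\Omega)/U$ is the set of $\Omega$-points of a smooth projective curve $X_U$ over $\Q$, possibly geometrically disconnected, and $\Sh=\varprojlim X_U$.

Over $\C$, the bottom curve $X_\calK$ is the quotient of the upper half plane by the $(2,4,6)$ triangle group. The group $\calK$ acts freely on $\Sh(\Omega)$ except above three points of $X_\calK$. There the stabilizers are cyclic of orders $2$, $4$, $6$. The three points are rational, since these orders differ. Choose the isomorphism $J\colon X_\calK\to\PP^1_\Q$ sending them to $2$, $-2$, $\infty$, respectively.

Over a $p$-adic field, an abelian surface with an action of $B$ has potentially good reduction.

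\subsection{Twists of the tower}\label{S:twists}

Let $\rho\colon G_F\to\calK$ be a continuous homomorphism. A \emph{$\rho$-point over $F$} is a point $\xi\in\Sh(\Fbar)$ with $\sigma\xi=\xi\rho(\sigma)$ for all $\sigma\in G_F$. Define $\rho$-points over $F_w$ in the same way, using $\Fbar_w$ and $G_w$.

Since $\Q^\times$ is discrete in $N$, we can lift $\rho$ to a continuous map $\trho\colon G_F\to N$ that is a homomorphism on an open subgroup. Then $(A,\eta)$ is a $\rho$-point exactly when there are $B$-linear isogenies $\mu_\sigma\colon\sigma A\to A$ with
\begin{equation}\label{E:mu}
\mu_\sigma\circ\sigma\circ\eta=\eta\circ\trho(\sigma).
\end{equation}
The $\mu_\sigma$ are unique. If we choose a model of $A$ over a finite extension, then $\mu_\sigma=1$ for $\sigma$ near $1$, because $\End A$ is discrete in $\End V(A)$.

Let $\bar\rho\colon G_F\to B_2^\times/\Q_2^\times$ be the homomorphism induced by the $2$-adic component of $\rho$. Call a finite place $v\nmid2$ \emph{rigid} if the elements $\trho(\sigma)_2\in B_2^\times$, for $\sigma\in G_v$, do not all commute. They then generate the division algebra $B_2$.

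If $v$ is not rigid, then $\bar\rho(G_v)\subset L^\times/\Q_2^\times$ for a quadratic field $L\subset B_2$, and this group embeds in $L^\times$ by $b\mapsto b/\bar b$. Therefore
\begin{equation}\label{E:rigid}
\text{$v\nmid 2$ is rigid if $\bar\rho(G_v)$ is nonabelian, or is finite and not cyclic.}
\end{equation}

\subsection{Surviving points and twists}\label{S:triples}

Let $C$ be a sextic Kummer curve, and let $e_1,e_2,e_3\in\PP^1(F)$ be distinct branch points. Choose linear forms $a,b,c$ over $F$ vanishing at $e_1,e_2,e_3$, respectively, with $a+b+c=0$. Put $u=a/b$, and map $C$ to $X_\calK$ by
\begin{equation}\label{E:J}
J=u+\frac1u,\qquad\text{so that}\qquad J-2=\frac{(a-b)^2}{ab},\quad J+2=\frac{c^2}{ab}.
\end{equation}
We denote this map by $(e_1,e_2;e_3)$. It is symmetric in $e_1$ and $e_2$.

Its ramification indices above $2$, $-2$, $\infty$ are divisible by $2$, $4$, $6$. By Abhyankar's lemma, for $U$ open and normal in $\calK$, the normalization $T_U$ of $C\times_{X_\calK}X_U$ is an \'etale $\calK/U$-torsor over $C$. The torsor $\varprojlim T_U$ becomes trivial over $(C_s)_\Fbar$. A trivialization gives a morphism
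\[
\Xi\colon (C_s)_\Fbar\longrightarrow\Sh_\Fbar
\]
lifting $J$, and any two trivializations differ by a unique element of $\calK$. So $\sigma\Xi=\Xi\rho(\sigma)$ for a continuous homomorphism $\rho\colon G_F\to\calK$. For every place $w$, the point $\xi_w=\Xi(\tilde P_w)$ is a $\rho$-point over $F_w$. We say that $(e_1,e_2;e_3)$ is \emph{rigid at $v$} if $v$ is rigid for this $\rho$.

\section{An isogeny theorem over $p$-adic fields}\label{S:tate}

\begin{lemma}\label{L:tate}
Let $L/\Q_p$ be finite, with absolute Galois group $G_L$, and let $E$ be a number field. Let $\calA_1,\calA_2$ be abelian varieties over $L$ with $E$-action and potentially good reduction. Suppose that $V_\lambda(\calA_1)$ and $V_\lambda(\calA_2)$ are absolutely irreducible for some $\lambda\nmid p$. Let $\psi\colon V_p(\calA_1)\to V_p(\calA_2)$ be an $E$-linear isomorphism of $G_L$-modules. Then there is an $E$-linear isogeny $h\colon\calA_1\to\calA_2$ over $L$ with $V_p(h)\in(E\otimes\Q_p)^\times\psi$.
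\end{lemma}

\begin{proof}
Choose a finite Galois extension $L'/L$, with group $\Gamma$, over which both varieties have good reduction. Then $\Gamma$ acts semilinearly on their smooth proper models, and hence on the special fibers $\bar\calA_i$. Put
\[
H=\Hom_E(\bar\calA_1,\bar\calA_2)^\Gamma .
\]
Specialization embeds $H\otimes_EE_\lambda$ in $\Hom_{G_L}(V_\lambda(\calA_1),V_\lambda(\calA_2))$. So $\dim_EH\le1$ by Schur's lemma.

By Tate's theorem on $p$-divisible groups \cite{Tat}, $\psi$ comes from a quasi-isogeny between the $p$-divisible groups of the models, which is $E$-linear and $\Gamma$-invariant. By Tate's theorem at $p$ over finite fields \cite{WM}, its reduction $\bar\psi$ lies in $H\otimes\Q_p$. Hence $H=E\bar h$ for some $\bar h\ne0$, and $\bar\psi=e\bar h$ with $e\in E\otimes\Q_p$. Since $\bar\psi$ is invertible, so is $e$.

Thus the map induced by $\bar h$ on $p$-divisible groups lifts to $e^{-1}\psi$. By the Serre--Tate theorem \cite[\S1]{Kat} and Grothendieck's existence theorem, $\bar h$ lifts to a homomorphism $h$ with $V_p(h)=e^{-1}\psi$. It is an isogeny. It is $E$-linear and $\Gamma$-invariant because $V_p(h)$ is.
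\end{proof}

\section{From local points to a global point}

\begin{theorem}\label{T:global}
Suppose that $\rho\colon G_F\to\calK$ has a $\rho$-point over every $F_w$, and has at least one rigid place. Then there is a $\rho$-point $\xi$ over $F$ such that, for every rigid $v$, every $\rho$-point over $F_v$ lies in $\xi\Af^\times$.
\end{theorem}

The proof occupies this section.

\subsection{Linearization}

We follow \cite[\S6]{Rib}. The $2$-cocycle $\trho(\sigma)\trho(\tau)\trho(\sigma\tau)^{-1}$ is locally constant with values in $\Q^\times$. By a theorem of Tate, $H^2(G_F,\Qbar^\times)=0$ for the trivial action. So there are a number field $E$ and a locally constant function $\beta\colon G_F\to E^\times$ such that
\[
r(\sigma)=\beta(\sigma)\trho(\sigma)
\]
is a homomorphism. We may enlarge $E$ at any time, and we assume that it splits $B$.

Fix an idempotent $\epsilon\in B\otimes E$ of rank $1$. The space $W=\epsilon(V_0\otimes E)$ has dimension $2$ over $E$, and $r$ is a representation on $W\otimes\Af$. Denote its components by $r_\lambda$. For a pair $(A,\eta)$, put $A^\natural=\epsilon(A\otimes E)$. This is an abelian variety of dimension $[E:\Q]$ with $E$-action, and $\eta$ induces an isomorphism $\eta^\natural\colon W\otimes\Af\to V(A^\natural)$. Morita equivalence gives
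\begin{equation}\label{E:morita}
\Hom_E(A^\natural,A'^\natural)=\Hom_B(A,A')\otimes E,
\end{equation}
and likewise for Tate modules.

Let $(A,\eta)$ be a $\rho$-point over $F_w$. By \eqref{E:mu}, the isogenies $\beta(\sigma)\mu_\sigma^\natural$ satisfy the cocycle condition. Descent up to isogeny is effective \cite[Theorem 8.2]{Rib}. So $A^\natural$ has a model $\calA_w$ over $F_w$, with $E$-action, such that
\begin{equation}\label{E:local}
\text{$\eta^\natural$ is an isomorphism from $r|_{G_w}$ to $V(\calA_w)$.}
\end{equation}

\begin{lemma}\label{L:system}
The representations $r_\lambda$ have the following properties.
\begin{enumerate}
\item[(a)] Each is unramified almost everywhere. For $w$ finite, the trace of an element of the Weil group at $w$ lies in $E$, and is the same for all $\lambda$ of residue characteristic different from that of $w$.
\item[(b)] Each is totally odd. For almost all $\ell$ and all $\lambda\mid\ell$, the representation $r_\lambda$ is crystalline above $\ell$, with Hodge--Tate weights $0,1$ at every embedding.
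\item[(c)] If $v$ is rigid and lies above $p$, then $r_\lambda|_{G_v}$ is absolutely irreducible for all $\lambda\nmid p$.
\item[(d)] For infinitely many $\ell$ and all $\lambda\mid\ell$, the reduction of $r_\lambda$ is absolutely irreducible on $G_{F(\zeta_\ell)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each $\calA_w$ has potentially good reduction, so inertia at $w\nmid\ell$ has finite image. The image of $r_\lambda$ has a torsion-free open normal subgroup, which contains the image of almost every inertia group. This proves the first claim. An element of the Weil group acts through an $E$-linear endomorphism of the reduction of $\calA_w$ \cite{ST}, which gives the second.

(b) At a real place, complex conjugation acts $E$-linearly on $H_1(\calA_w(\C),\Q)\simeq E^2$. It reverses the complex structure, so it is not $\pm1$, and its determinant is $-1$. By (a) and the N\'eron--Ogg--Shafarevich criterion, almost all $\calA_w$ have good reduction. The Lie algebra of $A$ is the simple module over $B\otimes\Fbar_w$, so that of $A^\natural$ is free of rank $1$ over $E\otimes\Fbar_w$. This gives the weights.

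(c) For $\lambda\mid2$ this holds because the $\trho(\sigma)_2$ generate $B_2$. Absolute irreducibility can be read off from traces, so (a) gives the other cases.

(d) Let $v$ be rigid. By (c), a power of Frobenius at $v$ acts as a scalar. So the projective image of $G_v$ is finite, and by (a) its order is independent of $\lambda\nmid p$. Hence for large $\ell$ the reduction of $r_\lambda$ is absolutely irreducible on $G_v$. If it were reducible on $G_{F(\zeta_\ell)}$, then by Clifford theory it would be induced from the quadratic subextension $F(\sqrt{\pm\ell})$ of the cyclic extension $F(\zeta_\ell)/F$. This is impossible when $v$ splits there, as it does for $\ell\equiv1\pmod{4p}$.
\end{proof}

\subsection{An abelian variety over $F$}

We use the following known case of the Fontaine--Mazur conjecture.

\begin{theorem}\label{T:FM}
Let $\ell\ge7$ be unramified in $F$. Let $r'\colon G_F\to\GL_2(\Qbar_\ell)$ be continuous, unramified almost everywhere, totally odd, and crystalline above $\ell$ with Hodge--Tate weights $0,1$ at every embedding. Suppose that its reduction is irreducible on $G_{F(\zeta_\ell)}$, and that $r'|_{G_v}$ is irreducible for some finite $v\nmid\ell$. Then $r'$ is a summand of $V_\ell(\calA')\otimes\Qbar_\ell$ for an abelian variety $\calA'$ over $F$.
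\end{theorem}

This is contained in \cite[Corollary 1.1.2(4)]{Sno}. It also follows from published results, as follows. By \cite[Theorem C]{BLGGT}, $r'$ is automorphic over a totally real Galois extension of $F$. By solvable descent, it is automorphic over the decomposition field $F'$ of a place above $v$. The corresponding form has parallel weight $2$ and is supercuspidal at that place. By Jacquet--Langlands and \cite{Car}, $r'|_{G_{F'}}$ occurs in the Jacobian of a Shimura curve over $F'$. Take $\calA'$ to be the Weil restriction of this Jacobian.

By Lemma~\ref{L:system}, the theorem applies to some $r_\lambda$. Enlarge $E$ so that $\End(\calA')\otimes E$ is a product of matrix algebras over $E$. By Faltings' theorems \cite{Fal}, a primitive idempotent of this algebra cuts out a factor $\calA$ of $\calA'\otimes E$ with $V_\lambda(\calA)\simeq r_\lambda$. Since $\End_E(\calA)=E$, the same theorems show that all components of $V(\calA)$ are absolutely irreducible. Their Frobenius traces lie in $E$ and do not depend on the component. By Lemma~\ref{L:system}(a) and the Chebotarev density theorem,
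\begin{equation}\label{E:all}
V_\lambda(\calA)\simeq r_\lambda\quad\text{as $G_F$-modules, for every $\lambda$.}
\end{equation}

\subsection{Proof of Theorem~\ref{T:global}}

Let $v\mid p$ be rigid, and let $(A,\eta)$ be a $\rho$-point over $F_v$. Composing the isomorphisms \eqref{E:local} and \eqref{E:all} gives $\psi\colon V_p(\calA_v)\to V_p(\calA)$. By Lemma~\ref{L:system}(c), we may apply Lemma~\ref{L:tate} to obtain an isogeny $h\colon\calA_v\to\calA_{F_v}$.

Then $A$ is an isogeny factor of $\calA^2$ over $\Fbar_v$. Homomorphisms of abelian varieties do not change under extension of algebraically closed fields. So $A$, its $B$-action, and $h$ all descend to $\Fbar$. In particular $(A,\eta)\in\Sh(\Fbar)$.

We claim that
\[
\iota=h\circ\eta^\natural\colon W\otimes\Af\longrightarrow V(\calA)
\]
is $G_F$-equivariant. It suffices to see that each $\iota_\lambda$ is a scalar multiple of the isomorphism \eqref{E:all}. For $\lambda\mid p$ this holds by the choice of $h$. For $\lambda\nmid p$ it holds by Schur's lemma, since $\iota$ is $G_v$-equivariant.

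For $\sigma\in G_F$, put
\[
m_\sigma=\eta\,\trho(\sigma)\,\eta^{-1}\sigma^{-1}\in\Hom_B(V(\sigma A),V(A)).
\]
The claim says that $\beta(\sigma)m_\sigma^\natural$ is induced by the isogeny $h^{-1}\circ\sigma(h)$. By \eqref{E:morita}, $m_\sigma\otimes1$ lies in $\Hom_B(\sigma A,A)\otimes E$. Applying a $\Q$-linear retraction $E\to\Q$ shows that $m_\sigma\in\Hom_B(\sigma A,A)$. Thus \eqref{E:mu} holds for all $\sigma\in G_F$, and $(A,\eta)$ is a $\rho$-point over $F$.

It remains to compare two such points. Let $(A',\eta')$, $h'$, $\iota'$ arise from a second local $\rho$-point, at the same or another rigid place. Schur's lemma gives $\iota=e\iota'$ with $e\in(E\otimes\Af)^\times$. Hence
\[
h'^{-1}h=e\cdot(\eta'\eta^{-1})^\natural .
\]
Use \eqref{E:morita} and expand both sides in a $\Q$-basis of $E$. This gives a nonzero $k\in\Hom_B(A,A')$ and $z\in\Af$ with $V(k)=z\eta'\eta^{-1}$. The map $k$ is an isogeny, because $B$ cannot act on an elliptic curve in characteristic $0$. So $z\in\Af^\times$ and $(A,\eta)=(A',\eta')z$. \qed

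\section{Explicit equations}

\subsection{Three covers of $X_\calK$}

The algebra $B_2$ is that of Hamilton's quaternions over $\Q_2$, and $\OO_2$ is the completed Hurwitz order. The group $B_2^\times/\Q_2^\times(1+2\OO_2)$ has order $24$. The Hurwitz units and $1+i$ generate a copy of $S_4$ modulo scalars. This copy injects into the quotient, because $i\not\equiv1\pmod{2\OO_2}$. We obtain homomorphisms
\[
\theta\colon\calK\to S_4,\qquad \omega\colon\calK\to\{\pm1\},\quad \omega(g)=(\nrd g_2,-1)_2,
\]
where $(\ ,\ )_2$ is the Hilbert symbol. Both factor through $B_2^\times/\Q_2^\times$.

\begin{lemma}\label{L:equations}
The covers of $X_\calK$ attached to the action of $S_4$ on four letters, to its transitive action on three letters, and to $\omega$ are given over $\Q$ by
\begin{equation}\label{E:covers}
Z^3(4-Z)=\frac{108}{J+2},\qquad Y^3-3Y=J,\qquad T^2=\kappa(J-2),
\end{equation}
for some $\kappa\in\Q^\times$.
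\end{lemma}

\begin{proof}
The stabilizer of $(A,\eta)$ is a subgroup of $\End_B(A)^\times/\Q^\times$, so it injects into $B_2^\times/\Q_2^\times$. An element of order $4$ there is represented by a conjugate of $1+i$, of norm $2$. An element of order $6$ is represented by a conjugate of $2+\zeta_3$, of norm $3$. So inertia at $J=-2$ maps under $\theta$ to a $4$-cycle, with $\omega=1$. Inertia at $J=\infty$ maps to a $3$-cycle, with $\omega=-1$. Suitable generators of the three inertia groups have product $1$. So inertia at $J=2$ maps to a transposition, with $\omega=-1$. This gives the third equation.

The quartic cover is geometrically connected, with cycle types $(4)$, $(3,1)$, $(2,1,1)$, so it has genus $0$. The point above $-2$, and the triple and simple points above $\infty$, are rational. Place them at $Z=\infty,0,4$. Then $1/(J+2)$ is a constant multiple of $Z^3(4-Z)$. The remaining critical point $Z=3$ lies above $J=2$, which fixes the constant.

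The cubic cover is totally ramified above $\infty$ and has a double point above each of $2$ and $-2$. Placing these at $Y=\infty,-1,1$ gives the second equation.
\end{proof}

For $J=u+1/u$ with $u\ne\pm1$, the cubic has discriminant $-27(u-1/u)^2$ and roots $\zeta_3^ju^{1/3}+\zeta_3^{-j}u^{-1/3}$. So its splitting field over a field containing $u$ is obtained by adjoining $\zeta_3$ and $u^{1/3}$. By \eqref{E:J}, the third equation adjoins $\sqrt{\kappa u}$.

\subsection{Rational values of sixth roots}

We return to the situation of Section~\ref{S:triples}.

\begin{proposition}\label{P:value}
Let $\phi\in F(C_s)$ satisfy $\phi^6\in F^\times u$. There is a point of $\PP^1(F)$ that equals $\phi(\tilde P_v)$ for every place $v$ at which $(e_1,e_2;e_3)$ is rigid.
\end{proposition}

\begin{proof}
We may assume that there is such a place. Let $U=\ker\theta\cap\ker\omega$, let $\Xi_U$ be the composition of $\Xi$ with the projection to $X_U$, and let $X^0$ be the component of $(X_U)_\Fbar$ that it dominates. The subfield $\Fbar(X^0)$ of $\Fbar(C_s)$ contains all roots of the equations \eqref{E:covers}. It therefore contains $u-1/u$, then $u$, and then a sixth root of $u$. So $\phi=\Phi\circ\Xi_U$ for a morphism $\Phi\colon X^0\to\PP^1_\Fbar$.

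For $\sigma\in G_F$ we have $\sigma\phi=\phi$ and $\sigma\Xi_U=\Xi_U\rho(\sigma)$. Hence
\[
(\sigma\Phi)(q\rho(\sigma))=\Phi(q)\qquad\text{for all $q\in X^0(\Fbar)$.}
\]
Now let $q$ be the image of the point $\xi$ of Theorem~\ref{T:global}. The group $\Af^\times$ acts trivially on $X_U$. So $q=\Xi_U(\tilde P_v)$ for every rigid $v$. Thus $q\in X^0(\Fbar)$ and $\phi(\tilde P_v)=\Phi(q)$. Finally
\[
\sigma(\Phi(q))=(\sigma\Phi)(\sigma q)=(\sigma\Phi)(q\rho(\sigma))=\Phi(q).\qedhere
\]
\end{proof}

\section{The local test for rigidity}\label{S:test}

The restriction of $(\theta,\omega)\circ\rho$ to $G_v$ is the class of the fiber of $T_U$ at $P_v$, where $U=\ker\theta\cap\ker\omega$. This class is a locally constant function on $C(F_v)$. So we may compute it at a point $P'\in C(F_v)$ near $P_v$ at which $J\ne\pm2,\infty$, and there it is described by \eqref{E:covers}. One point $P'$ serves for all triples of branch points. In this section $a,b,c$ and $u=a/b$ denote values at $P'$, and $v$ also denotes the normalized valuation.

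\begin{lemma}\label{L:test}
The map $(e_1,e_2;e_3)$ is rigid at a finite place $v\nmid2$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\zeta_3\notin F_v$, and $u$ is not a cube in $F_v$.
\item[(b)] $F_v=\Q_3$ and $v(a)=v(b)\le v(c)-2$.
\item[(c)] $F_v=\Q_3$, and neither $\kappa u$ nor $-3\kappa u$ is a square in $\Q_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply \eqref{E:rigid}.

(a) The cubic has Galois group $S_3$.

(b) The quartic is $Z^4-4Z^3+108ab/c^2$. Its constant term has odd negative valuation. By the Newton polygon, a root generates a totally ramified extension of degree $4$. This extension is not Galois, since $\sqrt{-1}\notin\Q_3$. So the Galois group is nonabelian.

(c) The group $\bar\rho(G_v)$ surjects onto $\Gal(\Q_3(\sqrt{-3},\sqrt{\kappa u})/\Q_3)$, which is not cyclic. It remains to show that $\bar\rho(G_v)$ is finite. Write $\xi_v=(A,\eta)$. The division algebra $B_3$ cannot act on a $\Q_3$-vector space of dimension $1$ or $2$. So the reduction of $A$ has $3$-rank $0$, and being a surface it is supersingular. Therefore an open subgroup of $G_v$ acts on $V_2(A)$ by scalars.
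\end{proof}

\begin{proposition}\label{P:three}
Suppose that $F_v=\Q_3$. Then at least two of the maps $(e_1,e_2;e_3)$, $(e_2,e_3;e_1)$, $(e_3,e_1;e_2)$ are rigid at $v$. If $t(P_v)=e_3$, then $(e_1,e_2;e_3)$ is rigid at $v$.
\end{proposition}

\begin{proof}
The ratios $a/b$, $b/c$, $c/a$ have product $1$. If one is not a cube, then two are not, and Lemma~\ref{L:test}(a) applies.

Otherwise we may scale so that $a,b,c$ are cubes in $\Z_3$, not all divisible by $3$. Cubes of units are $\pm1$ modulo $9$, and $a+b+c=0$. So after relabeling, $a$ and $b$ are units and $27\mid c$. Then $(e_1,e_2;e_3)$ is rigid by Lemma~\ref{L:test}(b). Also $a/b\equiv-1\pmod3$, so $a/b$ is not in the group generated by $-3$ and the squares. Hence $\kappa a/c$ and $\kappa b/c$ are not both in that group, and Lemma~\ref{L:test}(c) gives a second rigid map.

If $t(P_v)=e_3$, then $c/a$ is as small as we please, and Lemma~\ref{L:test}(b) applies.
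\end{proof}

\section{End of proof}

\subsection{Assembling the coordinates}

Let $C$ be a sextic Kummer curve with branch points $e_1,\dots,e_n\in\PP^1(F)$, and let $P$ survive descent. For a finite place $v$, form the graph $\Delta_v$ whose vertices are the $e_i$ different from $t(P_v)$. Join $e_i$ to $e_j$ if $(e_i,e_j;e_m)$ is rigid at $v$ for some $m$.

\begin{lemma}\label{L:graph}
If $\Delta_v$ is connected, then $P_v\in C(F)$.
\end{lemma}

\begin{proof}
Let $l_i$ be a linear form over $F$ vanishing at $e_i$. By Lemma~\ref{L:root}, choose $\phi_i\in F(C_s)$ with $\phi_1=1$ and $\phi_i^6=d_il_i/l_1$, where $d_i\in F^\times$. The map $(\phi_1:\dots:\phi_n)$ sends $C_s$ onto a curve $D\subset\PP^{n-1}_F$. This curve is the inverse image of the line $(d_1l_1:\dots:d_nl_n)$ under the sixth power map. It is smooth, because the line meets the coordinate hyperplanes in distinct points.

By Kummer theory, $\Fbar(D)$ is the maximal abelian extension of $\Fbar(t)$ of exponent $6$ unramified outside the $e_i$. The Galois group of $\Fbar(C)/\Fbar(t)$ is abelian and generated by inertia groups, so it has exponent $6$. Hence
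\[
F(C)\subseteq\Fbar(D)\cap F(C_s)=F(D),
\]
and $C_s\to C$ factors through $D$ over $F$.

Let $Q\in D(F_v)$ be the image of $\tilde P_v$. Its nonzero coordinates correspond to the vertices of $\Delta_v$. By Proposition~\ref{P:value}, applied to $\phi_i/\phi_j$, the ratio of two coordinates joined by an edge lies in $F$. So $Q\in D(F)$, and $P_v\in C(F)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:split}}

Apply Proposition~\ref{P:three}. If $t(P_v)$ is not a branch point, then any three vertices of $\Delta_v$ span at least two edges. If it is a branch point, then $\Delta_v$ is a complete graph. In both cases $P_v\in C(F)$ by Lemma~\ref{L:graph}.

Now suppose that $P_v$ is trivial, say $t(P_v)=e_3$. Then $(e_1,e_2;e_3)$ is rigid at $v$. Theorem~\ref{T:global} gives a $\rho$-point $(A,\eta)$ over $F$ with $J=-2$. Its stabilizer has order $4$. So $\End_B(A)=\Q(i)$, and $g=\eta^{-1}(1+i)\eta$ lies in $N$. In particular $A$ is isogenous to the square of an elliptic curve with complex multiplication by $\Q(i)$.

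Let $w$ lie above a prime $p\equiv1\pmod4$, and write $\xi_w=(A_w,\eta_w)$. By \eqref{E:mu}, there is an open subgroup $G'\subset G_w$ for which $\eta$ and $\eta_w$ identify $\trho|_{G'}$ with both $V(A)$ and $V(A_w)$. The reduction of $A$ is ordinary, its Frobenius generates $\Q(i)$, and the connected-\'etale sequence of $V_p(A)$ splits. The same three statements therefore hold for $A_w$. By the Serre--Tate theorem, the Frobenius of the reduction of $A_w$ lifts. So $\Q(i)\subseteq\End_B(A_w)$.

For every prime $\ell$, the group $\trho(G')_\ell$ contains a nonscalar element. So its commutant in $B_\ell$ has dimension at most $2$. This commutant contains the two copies of $\Q(i)\otimes\Q_\ell$ coming from $A$ and $A_w$, so they coincide. Hence the $\ell$-component of $\eta_w^{-1}(1+i)\eta_w$ is $g_\ell$ or $\bar g_\ell$. It follows that this element lies in $N$. So the stabilizer of $\xi_w$ in $\calK$ has an element of order $4$. This means $J(P_w)=-2$, that is, $t(P_w)=e_3$.

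The places of $F(i)$ above primes $p\equiv1\pmod4$ have density $1$. By Theorem~\ref{T:stoll}, the base change of $P$ to $F(i)$ is a rational point. Looking above $v$ shows that this point is $P_v\in C(F)$. So $P_w=P_v$ for all finite $w$. Theorem~\ref{T:stoll}, applied over $F$ to $Z=\{P_v\}$, takes care of the real places. \qed

\subsection{Proof of Theorem~\ref{T:generic}}

Let $F$ be the splitting field of $f$, which is totally real. Base change $C$, $C_s$ and $P$ to $F$, and let $v$ be a place above $p$.

Over $\Z_p$, the form $f$ is a product of $n-2$ linear forms and a quadratic form whose discriminant has valuation $1$. So $F_v/\Q_p$ is ramified of degree $2$, and $\zeta_3\notin F_v$. The roots are integral at $v$. Exactly one pair $\{e,e'\}$ of roots has $v(e-e')=1$, and all other differences are units. Call it the \emph{close pair} at $v$.

Take the point $P'$ of Section~\ref{S:test} in $C(\Q_p)$, with coprime coordinates $x,y\in\Z_p$. Then $f(x,y)$ is a nonzero sixth power in $\Q_p$. If $(x:y)$ reduced to the double root, then $f(x,y)$ would have $p$-adic valuation $1$. So $x-ey$ and $x-e'y$ are units. At most one of the other factors $x-e''y$ is a nonunit, and its valuation is divisible by $6$.

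For a third root $e''$, take
\[
a=(e'-e'')(x-ey),\qquad b=(e''-e)(x-e'y),\qquad c=(e-e')(x-e''y).
\]
Then $a+b+c=0$, $v(a)=v(b)=0$, and $v(c)\equiv1\pmod6$. By Lemma~\ref{L:test}(a),
\begin{equation}\label{E:close}
\text{$(e,e'';e')$ and $(e',e'';e)$ are rigid at $v$, for every third root $e''$.}
\end{equation}
So $\Delta_v$ is connected. By Lemma~\ref{L:graph}, there is $R_v\in C(F)$ whose image in $C(F_v)$ is $P_p$.

If the close pairs at $v$ and $v'$ share a root, then by \eqref{E:close} some map is rigid at both places. Its function $u$ is a coordinate on $\PP^1$, so Proposition~\ref{P:value} gives $t(R_v)=t(R_{v'})$. Every pair of roots is close at some place, since $\Gal(F/\Q)=S_n$. Hence $t(R_v)$ is a point $t_0\in\PP^1(F)$ independent of $v$. Its image in $\PP^1(F\otimes\Q_p)$ is $t(P_p)\in\PP^1(\Q_p)$, which is Galois invariant. So $t_0\in\PP^1(\Q)$.

Write $t_0=(x_0:y_0)$ with $x_0,y_0\in\Z$, and $R_v=(x_0,y_0,z_0)$ with $z_0\in F$. Since $z_0^6\in\Q$ and $F$ is real, every conjugate of $z_0$ is $\pm z_0$. So $\Q(z_0)$ is $\Q$ or the unique quadratic subfield $\Q(\sqrt{\disc f})$ of $F$. The latter is ramified at $p$, whereas $z_0$ maps into $\Q_p$. Hence $P_p\in C(\Q)$.

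Finally we count. The forms with distinct real roots fill a nonempty open semialgebraic cone, so they have positive density, and they are equidistributed modulo any fixed integer. By Hilbert irreducibility, $100\%$ of them have Galois group $S_n$. For $p>n$ with $p\equiv2\pmod3$, the hypothesis at $p$ is a condition modulo $p^2$, of density
\[
\Bigl(1-\frac1p\Bigr)^2\,\frac{1}{p^{n-1}}\binom{p-1}{n-2}\ \gg_n\ \frac1p .
\]
These conditions are independent, and the sum of their densities diverges. So the forms that satisfy none of them have density $0$. \qed

\subsection{Proof of Corollary~\ref{C:main}}

(a) By the theorems, no adelic point survives. A given torsor has only finitely many twists with points everywhere locally, so the adelic points that lift to one of its twists form a closed set. By compactness, finitely many of these sets have empty intersection. Take the fiber product of the corresponding torsors.

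(b) In Theorem~\ref{T:generic} no trivial point is rational, so in that case nothing survives. In Theorem~\ref{T:split}, every surviving point is rational by the last assertion. If $C'\to C$ is nonconstant, a surviving point of $C'$ maps to a surviving point of $C$. It therefore lies in a single fiber, and is rational by Theorem~\ref{T:stoll}.

(c) By the $p$-adic section conjecture and its real analogue \cite{Moc}, every section comes from a point at each place. Conjugacy classes of such sections correspond bijectively to surviving adelic points \cite[Theorem 2.7]{BKL}. Now apply the theorems and (b). \qed

\end{document}
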